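# Multifractal rigidity for Anosov diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The multifractal rigidity conjecture of Barreira, Pesin and Schmeling predicts that a hyperbolic system can be recovered from finitely many multifractal spectra. We prove a typical form of this conjecture for smooth transitive Anosov diffeomorphisms in every dimension, with no conformality, bunching or closeness assumption. Among systems satisfying explicit non-degeneracy conditions, one entropy spectrum determines the manifold, the diffeomorphism and the potential, up to smooth conjugacy, time reversal and cohomology. The conditions hold for a generic diffeomorphism and a typical smooth potential with a periodic maximising measure. With no assumption on maximising measures, generic Anosov diffeomorphisms are distinguished by the joint spectrum of finitely many powers of a typical observable. On a torus, two powers suffice.

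## 1. Introduction

### 1.1. Overview and basic concepts

A multifractal spectrum records the sizes of the sets on which a time average takes prescribed values. The basic example is the entropy spectrum for Birkhoff averages,
$$\mathcal B^\varphi(\alpha)=h_{\rm top}\{x \mid \tfrac1nS_n\varphi(x)\to\alpha\},\qquad S_n\varphi=\sum_{j=0}^{n-1}\varphi\circ f^j .$$
For hyperbolic systems the direct problem is well understood: $\mathcal B^\varphi$ is the Legendre transform of the pressure $q\mapsto P(q\varphi)$. Climenhaga [C11] develops and surveys this theory.

This paper concerns the inverse problem. Barreira, Pesin and Schmeling [BPS97a, BPS97b] proposed that multifractal spectra should classify hyperbolic systems up to smooth equivalence, and the survey in [C11] ends with this expectation. The published results of this kind that we know of concern families with finitely many parameters.

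We treat Anosov diffeomorphisms of arbitrary dimension. Theorem 1 says that two *regular* systems $(f,\varphi)$ with the same spectrum are smoothly isomorphic. Neither the manifold nor a topological conjugacy is given in advance. Theorem 2 says that regularity is typical once a periodic orbit maximises the average of $\varphi$. Corollary 2.2 removes this proviso by using a higher-order spectrum.

### 1.2. Description of approach

The proof has three parts.

1. As $q\to+\infty$, the equilibrium state of $q\varphi$ concentrates on the maximising orbit $O$, leaving it only for rare homoclinic excursions. We expand the pressure to all exponential orders. The expansion determines the set of Birkhoff sums of homoclinic orbits, but not which orbit has which sum (Theorem 3).

2. The accumulation points of this set come from widely separated excursions. From the way they are approached we recover the eigenvalues at $O$, the positions of homoclinic points, and the Taylor series of transition maps. This gives conjugacies on the stable and unstable manifolds of $O$ which agree at a dense set of intersections.

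3. These conjugacies could degenerate far out along the leaves. We show that they do not, by combining polynomial approximation with interpolation at homoclinic points (Theorem 4). This argument replaces the bounded distortion estimates of the conformal theory.

We assume that *both* systems are regular. Some hypothesis on the second is needed, since lifting to a finite cover preserves the spectrum. Regularity also excludes volume-preserving maps, because it forbids resonances. The following questions are left open.

**Problem 1.1.** Can one describe all systems, regular or not, that share the spectrum of a regular system?

**Problem 1.2.** Does the analogue of Theorem 1 hold for typical volume-preserving systems?

### 1.3. Outline of the paper

Section 2 gives the definitions and results. Section 3 discusses earlier work, and Section 4 gives applications. The proofs are in Section 5, and the standard facts they use are collected in Section 6.

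## 2. Definitions and results

### 2.1. Spectra and pressure

Throughout, $M$ is a closed connected manifold of dimension $D$, and $f$ is a transitive $C^\infty$ Anosov diffeomorphism of $M$. For continuous $\Phi\colon M\to\mathbb R^k$, define $\mathcal B^\Phi$ as above, using Bowen's entropy and the value $-\infty$ for the empty set. Since $f$ has specification, [TV03] and the variational principle give
$$\mathcal B^\Phi(\alpha)=\sup\Big\{h_\mu(f)\ \Big|\ \int\Phi\,d\mu=\alpha\Big\},\qquad P(q\cdot\Phi)=\sup_\alpha\big(\mathcal B^\Phi(\alpha)+q\cdot\alpha\big).\tag{2.1}$$

A *system* is a pair $(f,\varphi)$ with $\varphi\in C^\infty(M)$. Objects attached to a second system carry a tilde. Two systems are *isomorphic* if there are a $C^\infty$ diffeomorphism $h\colon M\to\tilde M$ and $g\in C^\infty(M)$ such that
$$h\circ f=\tilde f^{\pm1}\circ h,\qquad \tilde\varphi\circ h-\varphi=g\circ f-g .$$
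By (2.1), isomorphic systems have the same spectrum.

### 2.2. Homoclinic data

Let $O$ be a periodic orbit of least period $N$, and fix $p\in O$. Let $\beta$ be the average of $\varphi$ on $O$, and put $\psi=\beta-\frac1NS_N\varphi$. This function is cohomologous to $\beta-\varphi$ and vanishes on $O$. A *homoclinic orbit* is an orbit $v$ in $W^s(O)\cap W^u(O)$ other than $O$. Its *energy* is
$$E(v)=\sum_{x\in v}\psi(x).$$

We call $O$ *non-resonant* if the eigenvalues $\lambda_1,\dots,\lambda_D$ of $Df^N_p$ satisfy no relation $\prod\lambda_i^{k_i}=1$ with $k\in\mathbb Z^D\setminus\{0\}$. For a $C^\infty$-generic $f$, every periodic orbit is non-resonant.

For such an orbit there are smooth coordinates $\xi_1,\dots,\xi_D$ on a small polydisc around $p$, and a smooth function $\chi$, such that
$$\xi_i\circ f^N=\lambda_i\xi_i,\qquad S_N\psi=\chi\circ f^N-\chi,\qquad \chi(p)=0$$
(see Section 6). Non-real coordinates come in conjugate pairs, and $\partial_i$ denotes $\partial/\partial\xi_i$. Call $i$ *stable* if $|\lambda_i|<1$, and *unstable* otherwise. Put $\theta_i=\lambda_i$ in the first case and $\theta_i=\lambda_i^{-1}$ in the second. Write $s$ and $y$ for the tuples of stable and unstable coordinates.

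A *segment* is a pair $v=(x,\ell)$, with $\ell\geq 1$, such that $x\in\{s=0\}$ and $f^\ell x\in\{y=0\}$. Its length is $\ell(v)=\ell$. If $x\ne p$, it represents a homoclinic orbit, which we also call $v$. The other segments representing this orbit are obtained by moving the two ends by multiples of $N$. Put
$$b_i(v)=\xi_i(x)\ \ (i\text{ unstable}),\qquad b_i(v)=\xi_i(f^\ell x)\ \ (i\text{ stable}).$$

By transversality, $(s,\,y\circ f^\ell)$ is a coordinate system centred at $x$. Express the following three functions in these coordinates:
$$Y_v=y,\qquad X_v=s\circ f^\ell,\qquad \Psi_v=\chi+S_\ell\psi-\chi\circ f^\ell .$$
Then $\Psi_v(0)=E(v)$, and $Y_v(0,\cdot)$ is a local diffeomorphism. Define
$$a_i(v)=\partial_i\Psi_v(0),\qquad c_i(v)=\partial_i^2\Psi_v(0)/a_i(v)^2 .$$
Moving the ends of $v$ only rescales the coordinates. So the vanishing of $a_i(v)$ or $b_i(v)$, and the value of $c_i(v)$, depend only on the orbit.

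### 2.3. Regular systems and main results

**Definition 2.1.** A system is *regular* if it has a periodic orbit $O$ with the following properties.

- **(R1)** The function $\psi$ differs by a continuous coboundary from a function $\psi^*\ge0$, and $O$ is the only full orbit contained in $\{\psi^*=0\}$.
- **(R2)** The orbit $O$ is non-resonant.
- **(R3)** The energies of the homoclinic orbits are linearly independent over $\mathbb Q$.
- **(R4)** For every $i$, the numbers $a_i(v)$ are non-zero, and distinct homoclinic orbits have distinct values of $c_i$.

**Theorem 1.** *Two regular systems are isomorphic if and only if they have the same entropy spectrum.*

In the next statement, "prevalent" is the notion of full measure from [HSY92].

**Theorem 2.** *Suppose that every periodic orbit of $f$ is non-resonant. There is a residual and prevalent set $\mathcal T_f\subset C^\infty(M)$ such that the following hold for $\varphi\in\mathcal T_f$.*

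1. *If a periodic measure maximises $\int\varphi\,d\mu$ among invariant probability measures, then $(f,\varphi)$ is regular.*
2. *For every periodic orbit $O$, the system $(f,-Q_O\circ\varphi)$ is regular, where $Q_O(t)=\prod_{x\in O}(t-\varphi(x))^2$.*
3. *The function $\varphi$ is injective on periodic points and takes infinitely many values on every non-periodic orbit.*

The hypothesis in (1) holds on a $C^1$-open and $C^1$-dense set of potentials [HLMXZ]. The next result does not need it.

**Corollary 2.2.** *Let $f,\tilde f$ be as in Theorem 2, and let $\varphi\in\mathcal T_f$ and $\tilde\varphi\in\mathcal T_{\tilde f}$. Suppose that $f$ has a periodic orbit of period at most $k$. If $(\varphi,\varphi^2,\dots,\varphi^{2k})$ and $(\tilde\varphi,\tilde\varphi^2,\dots,\tilde\varphi^{2k})$ have the same joint spectrum, then $f$ is $C^\infty$ conjugate to $\tilde f$ or to $\tilde f^{-1}$.*

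### 2.4. The pressure at low temperature

Let $v,w$ be segments. Let $z=(z^-,z^+)$ be a small vector, split into stable and unstable parts, with the same conjugation symmetry as $\xi$. With products taken coordinatewise, the equations
$$y=z^+\,Y_w(s,0),\qquad s=z^-\,X_v(0,y)\tag{2.2}$$
have a unique small solution $(s(z),y(z))$, and it is smooth in $z$.

For $z=\theta^n=(\theta_i^n)_i$ with $n$ large, this solution describes a segment $v\mathbf0^nw$. It follows $v$, goes $n$ times around $O$, and then follows $w$. Its initial point has unstable coordinate $Y_v(0,y(\theta^n))$, and
$$E(v\mathbf0^nw)=e_{vw}(\theta^n),\qquad e_{vw}(z):=\Psi_v(0,y(z))+\Psi_w(s(z),0).\tag{2.3}$$
Distinct large $n$ give distinct orbits.

Let $\Gamma$ be the countable set of all non-empty finite sums of energies of homoclinic orbits.

**Proposition 2.3.** *For a regular system, $\Gamma$ is a closed subset of $\mathbb R$ contained in $(0,\infty)$. Each $E(v)$ is isolated in $\Gamma$. The points of $\Gamma$ close to $E(v)+E(w)$, other than this number itself, have the form $E(v\mathbf0^nw)$ or $E(w\mathbf0^nv)$ with $n$ large.*

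**Theorem 3.** *For a regular system and every $L>0$, there is a distribution $\rho$ with compact support in $\Gamma$ such that*
$$P(-q\psi)=\langle\rho,e^{-q\,\cdot}\rangle+O(e^{-Lq})\qquad(q\to+\infty).$$
*The pressure function determines $\rho$ on $(-\infty,L)$. If $v$ is a segment with $0<2E(v)<L$, then $\rho=\frac1N\delta_{E(v)}$ near $E(v)$. Moreover, for every sufficiently short open interval $I\ni2E(v)$ with endpoints outside $\Gamma$,*
$$N\rho(I)=\lim_{n_1\to\infty}\big(\#\{n\le n_1\mid E(v\mathbf0^nv)\in I\}-n_1\big)-\frac12-\frac{\ell(v)}N.\tag{2.4}$$

### 2.5. Extension from stable and unstable manifolds

The last result needs no genericity assumption.

**Theorem 4.** *Let $O,\tilde O$ be periodic orbits of $f,\tilde f$. Let $H^u\colon W^u(O)\to W^u(\tilde O)$ and $H^s\colon W^s(O)\to W^s(\tilde O)$ be $C^\infty$ maps of leaves that intertwine $f$ with $\tilde f$. Let $J^u\subset W^u(O)$ and $J^s\subset W^s(O)$ be non-empty, open and relatively compact in the leaf topology, and put*
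$$Z=\bigcup_{n,m\ge0}f^nJ^u\cap f^{-m}J^s .$$
*Suppose that*

1. *$H^u=H^s$ on $Z$;*
2. *for every $k$, the $k$-jet of $H^u$ is bounded on $Z\cap J^s$, and the $k$-jet of $H^s$ is bounded on $Z\cap J^u$.*

*Then $Z$ is dense, and $H^u|_Z$ extends to a $C^\infty$ map $h\colon M\to\tilde M$ with $h\circ f=\tilde f\circ h$.*

## 3. History and survey of known results

### 3.1. Multifractal rigidity

The papers [BPS97a, BPS97b] establish rigidity for certain piecewise linear repellers and linear horseshoes with Bernoulli measures. Pollicott and Weiss [PW03] showed that the pressure function typically determines a potential of finite range. Exceptional non-rigid examples among Markov measures and piecewise linear maps were found by Barreira and Saraiva [BS08] and by Nakagawa [N16].

### 3.2. Rigidity from periodic orbits

For Anosov diffeomorphisms of surfaces, a topological conjugacy that matches periodic eigenvalues is smooth. De la Llave showed that this fails in dimension four [dL92]. Drach and Kaloshin [DK25] proved local rigidity of prevalent expanding circle maps from their unmarked multipliers. Their proof, like that of Theorem 4, interpolates smooth functions on exponentially fine nets.

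The idea of reading eigenvalues and transition maps from orbits that linger near a periodic orbit is taken from work on the *marked* length spectrum of planar billiards [BDKL20, DKL23]. Theorem 3 is a form of the Mayer expansion of statistical mechanics [R69]. The replacement of iterates by Taylor polynomials in Theorem 4 is in the spirit of Yomdin [Y87].

### 3.3. Periodic maximising measures

Yuan and Hunt [YH99] conjectured that periodic maximising measures are typical. This is known for Lipschitz potentials over expanding maps [Co16], for $C^1$ potentials over Anosov diffeomorphisms [HLMXZ], and for smooth potentials over analytic expanding circle maps [GSZ25]. The $C^\infty$ Anosov case would remove the hypothesis in Theorem 2(1). Our proofs use none of these results.

## 4. Examples and applications

### 4.1. Gibbs measures

The local entropy of the Gibbs measure $\mu_\varphi$ at $x$ is $P(\varphi)-\lim\frac1nS_n\varphi(x)$. Adding a constant to $\varphi$ does not affect regularity. Hence, if the Gibbs measures of two regular systems have the same entropy spectrum for local entropies, then a smooth conjugacy from $f$ to $\tilde f^{\pm1}$ carries one measure to the other.

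Their dimension spectra for pointwise dimensions therefore agree as well, although we have no formula for those spectra without conformality.

### 4.2. Mean and variance on tori

Every Anosov diffeomorphism of a torus is transitive and has a fixed point. So Corollary 2.2 applies with $k=1$. Generic Anosov diffeomorphisms of tori are distinguished, up to smooth conjugacy and inversion, by the entropies of the sets on which a typical observable has prescribed time mean and time variance.

## 5. Proofs

### 5.1. Proof of Theorem 1

We use Proposition 2.3 and Theorems 3 and 4, which are proved independently below.

Say that a sequence $x_n$ has the *expansion* $\sum e_\eta\eta^n$ if:

- the $\eta$ have modulus less than one and lie in a finitely generated torsion-free subgroup of $\mathbb C^*$;
- for each $\varepsilon>0$, only finitely many terms have $|\eta|>\varepsilon$, and their sum is $x_n+O(\varepsilon^n)$.

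The *rate* $r$ is the largest $|\eta|$ with $e_\eta\ne0$, or $0$ if there is none.

**Lemma 5.1.** *Suppose that $x_n$ has an expansion with rate $r>0$.*

1. *For every $\varepsilon>0$ there is $c>0$ such that $|x_n|\ge cr^n$ outside a set of upper density less than $\varepsilon$.*
2. *Suppose the $x_n$ are distinct, and that for large $n$ the term $x_n$ is term number $\sigma(n)$ of one of finitely many sequences of rate $r$. Then $\sigma(n)-n$ is bounded outside sets of arbitrarily small upper density.*
3. *Suppose $\tilde x_n$ also has an expansion, and that $x_n=\tilde x_{\sigma(n)}$ for a bijection $\sigma$ between cofinite subsets of $\mathbb N$. Suppose the $x_n$ are distinct. Then there is $k$ such that $\sigma(n)=n+k$ on a set of density one, and $x_n$ and $\tilde x_{n+k}$ have the same expansion.*

By (1), if a sequence with an expansion vanishes on a set of positive upper density, then all its coefficients vanish.

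*Proof.* (1) The vectors $((\eta/r)^n)_{|\eta|=r}$ equidistribute in a compact abelian Lie group, whose components correspond to arithmetic progressions. No ratio of two distinct $\eta$ is a root of unity. By the Vandermonde determinant, the leading sum therefore vanishes identically on no component. Its zero set has Haar measure zero, which gives the claim.

(2) If $|x_n|\ge cr^n$, then $\sigma(n)\le n+C$. If the corresponding lower bound holds for the other sequence at $\sigma(n)$, then $\sigma(n)\ge n-C$. The matching of terms is injective, so (1) shows that both hold outside a set of small upper density.

(3) By (1), $\#\{n\mid|x_n|\ge\delta\}/|\log\delta|\to1/|\log r|$ as $\delta\to0$. For a sequence of rate $0$ this limit is $0$. Thus the two rates agree.

Let $d$ be the order of the torsion subgroup of the group generated by all the $\eta$ and $\tilde\eta$. Suppose that $A_k=\{n\mid\sigma(n)=n+k\}$ has positive upper density in the class $j$ modulo $d$. Then $x_{j+dn}-\tilde x_{j+k+dn}$ has an expansion, and its coefficients vanish. So each $\eta$ with $e_\eta\neq0$ has a unique partner $\tilde\eta$ with $\tilde\eta^d=\eta^d$, and
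$$e_\eta\eta^j=\tilde e_{\tilde\eta}\tilde\eta^{j+k}.$$
Taking moduli determines $k$. By (2), this one set $A_k$ has density one. The displayed identity then holds for every $j$, so $\tilde\eta=\eta$. ∎

Now take two regular systems with the same spectrum. By (2.1) their pressure functions agree. By (R1), $\beta=\lim_{q\to\infty} P(q\varphi)/q$, so $\beta=\tilde\beta$ and $P(-q\psi)=P(-q\tilde\psi)$.

**Step 1: matching homoclinic orbits.** By Theorem 3, every energy of either system lies in the semigroup of the other. Hence $\Gamma=\tilde\Gamma$. By (R3), the energies are exactly the elements of $\Gamma\setminus(\Gamma+\Gamma)$. This gives a bijection $v\mapsto\tilde v$ of homoclinic orbits preserving energy. The masses of the atoms give $N=\tilde N$.

**Step 2: matching eigenvalues.** Call $v$ *good* if no $b_i(v)$ vanishes. There are infinitely many good orbits, by mixing. By (2.3) and (R2), the sequence $E(v\mathbf0^nw)-E(v)-E(w)$ has an expansion, given by the Taylor series of $e_{vw}$. Equations (2.2) give
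$$\left(\partial_ie_{vw}(0),\ \frac{\partial_i^2e_{vw}(0)}{\partial_ie_{vw}(0)^2}\right)=\begin{cases}\big(a_i(v)b_i(w),\ c_i(v)\big)&i\text{ unstable},\\ \big(a_i(w)b_i(v),\ c_i(w)\big)&i\text{ stable},\end{cases}\tag{5.1}$$
for good $v,w$.

Let $v$ be good. Proposition 2.3 gives a bijection $\sigma$ of cofinite sets such that
$$E(v\mathbf0^nv)=\tilde E(\tilde v\mathbf0^{\sigma(n)}\tilde v).\tag{5.2}$$
Every $\theta_i$ occurs in the expansion of the left side. By Lemma 5.1(3), it is a monomial with non-negative exponents in the $\tilde\theta_j$. The converse holds by symmetry. The two sets thus generate the same free commutative monoid. So $D=\tilde D$, and after reordering, $\theta=\tilde\theta$.

Moreover $e_{vv}(z)=\tilde e_{\tilde v\tilde v}(\theta^kz)$ as Taylor series, for some $k$. Hence $\tilde v$ is good and $\tilde c_i(\tilde v)=c_i(v)$. By symmetry, every good orbit of $\tilde f$ arises in this way.

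**Step 3: the direction of time.** Let $v\ne w$ be good orbits. The sequences for $(v,w)$, $(\tilde v,\tilde w)$ and $(\tilde w,\tilde v)$ all have rate $\max|\theta_i|$. By Proposition 2.3 and Lemma 5.1(1)–(2), the Taylor series $e_{vw}(z)$ equals
$$\tilde e_{\tilde v\tilde w}(\theta^kz)\qquad\text{or}\qquad\tilde e_{\tilde w\tilde v}(\theta^kz)$$
for some $k$.

Compare the second entries in (5.1), using $c_i(v)\neq c_i(w)$. In the first case, every index has the same type, stable or unstable, in both systems. In the second case, every index has opposite types. So the same case occurs for all pairs.

Inverting $\tilde f$ preserves regularity and exchanges the cases. We may therefore assume that $\lambda_i=\tilde\lambda_i$ and that
$$e_{vw}(z)=\tilde e_{\tilde v\tilde w}(\theta^{k(v,w)}z)\qquad\text{for all good }v,w.\tag{5.3}$$

**Step 4: matching positions.** Fix a good $w$. Lengthening $w$ or $\tilde w$, arrange that $k(w,w)=0$. Rescale the $\tilde\xi_i$ so that $\tilde b(\tilde w)=b(w)$. Then also $\tilde a(\tilde w)=a(w)$. After lengthening both segments equally, we may shrink the two charts to the same polydisc.

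For good $v$, the first entries in (5.1) and (5.3) give
$$b_i(v)=\theta_i^{k(w,v)}\tilde b_i(\tilde v)\ \ (i\text{ unstable}),\qquad b_i(v)=\theta_i^{k(v,w)}\tilde b_i(\tilde v)\ \ (i\text{ stable}).$$
So for each good segment $v$ we can choose the segment $\tilde v$ with
$$\tilde b(\tilde v)=b(v).\tag{5.4}$$
With this choice $k(v,w)=0$. The unstable coefficients of $e_{vw}$ then give $\tilde a_i(\tilde v)=a_i(v)$ for unstable $i$. It follows that $k(v,v)=0$. Thus in (5.2) we have $\sigma(n)=n$ on a set of density one.

**Step 5: matching lengths and transition maps.** For large $n$, the orbit $v\mathbf0^nv$ is good, and its partner is $\tilde v\mathbf0^{\sigma(n)}\tilde v$. By (5.4), the unstable coordinates of their initial points agree up to a power of $\theta^+$. Both tend to the same non-zero limit, so they are equal:
$$Y_v(0,y(\theta^n))=\tilde Y_{\tilde v}(0,\tilde y(\theta^{\sigma(n)})).\tag{5.5}$$
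Both $|y(\theta^n)|$ and $|\tilde y(\theta^n)|$ are comparable to $\max_{i\text{ unstable}}|\theta_i|^n$. Since $Y_v(0,\cdot)$ and $\tilde Y_{\tilde v}(0,\cdot)$ are local diffeomorphisms, $|\sigma(n)-n|$ is bounded, say by $C$.

There are arbitrarily large $n_1$ such that $\sigma$ fixes every integer within $C$ of $n_1$. For these $n_1$, the counts in (2.4) agree for the two systems. Hence
$$\ell(v)=\ell(\tilde v).\tag{5.6}$$

By (5.5) and Lemma 5.1(1), the maps $Y_v(0,y(z))$ and $\tilde Y_{\tilde v}(0,\tilde y(z))$ have the same Taylor series. When $z^-=0$, we have $y_i(z)=\tilde y_i(z)=z_ib_i(v)$. Since $v$ is good,
$$Y_v(0,\cdot)\text{ and }\tilde Y_{\tilde v}(0,\cdot)\text{ have the same Taylor series at }0.\tag{5.7}$$
The same argument applies to $X_v(\cdot,0)$.

**Step 6: the conjugacy.** Define $H^u$ and $H^s$ to be the identity in coordinates on the local unstable and stable manifolds of $p$. Extend them equivariantly to $W^u(O)$ and $W^s(O)$. Choose small open balls $J^u\subset\{s=0\}$ and $J^s\subset\{y=0\}$ on which none of the remaining coordinates vanishes.

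Every point of $Z$ lies on a good orbit. By (5.4) and (5.6), $H^u=H^s$ on $Z$, and this map is a bijection onto the corresponding set $\tilde Z$.

At the final point of a good segment $v$, use $y$ as a coordinate on the unstable leaf. There $H^u=\tilde f^\ell\circ H^u\circ f^{-\ell}$ is the map $\tilde Y_{\tilde v}(0,\cdot)^{-1}\circ Y_v(0,\cdot)$. By (5.7), it agrees with the identity to infinite order. Unstable leaves are uniformly smooth and uniformly transverse to $J^s$, so the jets of $H^u$ are bounded on $Z\cap J^s$. The same reasoning applies to $H^s$.

Applying Theorem 4 in both directions gives a $C^\infty$ diffeomorphism $h$ with $h\circ f=\tilde f\circ h$. By continuity $h(O)=\tilde O$.

The function $g=\tilde\psi\circ h-\psi$ vanishes on $O$ and has sum zero along every orbit through $Z$. Let $O'$ be any periodic orbit. For each large $n$, there is an orbit that starts in $J^u$, goes $n$ times around $O'$, and ends in $J^s$, with bounded transition times. Its $g$-sum is $n\sum_{O'}g+O(1)$. Hence $\sum_{O'}g=0$, and $g$ is a smooth coboundary by the Livšic theorem. The systems are isomorphic. The converse was noted in Section 2.1. ∎

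### 5.2. Proof of Theorem 2

Call a set *small* if it is meagre and shy, that is, its complement is residual and prevalent. Countable unions of small sets are small. The zero set of a non-zero continuous polynomial on $C^\infty(M)$ is small, since it is closed and meets every line in a suitable direction in a finite set.

*Property (3).* Failure of injectivity on periodic points is a countable union of hyperplanes. Next fix $m$. Consider those $\varphi$ for which some $x,fx,\dots,f^{m+D}x$ are distinct and carry at most $m$ values of $\varphi$. They form an $F_\sigma$ set.

Choose a finite-dimensional space of smooth functions that interpolates arbitrary values at any $m+D+1$ points. Polynomials in the coordinates of an embedding will do. In each translate of this space, a pattern of coincidences at a given $x$ imposes at least $D+1$ independent linear conditions. Since $x$ has only $D$ parameters, the exceptional functions have Lebesgue measure zero in that translate. So the exceptional set is small.

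*Condition (R1).* For $-Q_O\circ\varphi$, this follows from (3), with $\psi^*=Q_O\circ\varphi$.

For $\varphi$ itself, let $\mathcal C_O$ be the closed set of potentials maximised by $O$. Fix a smooth $g\ge0$ vanishing exactly on $O$. If $\varphi+\varepsilon g\in\mathcal C_O$ for some $\varepsilon>0$, then Mañé's lemma gives (R1) with $\psi^*\ge\varepsilon g$. The remaining points of $\mathcal C_O$ form a Borel subset of its boundary. This subset meets each line parallel to $g$ at most once, so it is small.

*Conditions (R3) and (R4).* Fix $O$ and its chart. The $2$-jet of $\Psi_v$ depends linearly and continuously on the potential, and only on its germs along $v$ and $O$ (see Section 6). In either case (1) or (2), failure of (R3) or (R4) therefore forces one of countably many continuous polynomials in $\varphi$ to vanish:
$$\sum_jm_jE(v_j),\qquad a_i(v),\qquad a_i(w)^2\,\partial_i^2\Psi_v(0)-a_i(v)^2\,\partial_i^2\Psi_w(0).$$

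A point of $v$ has a neighbourhood disjoint from $O$, from the rest of $v$, and from finitely many other homoclinic orbits. Changing the potential there changes the $2$-jet of $\Psi_v$ arbitrarily, and leaves the other orbits' jets fixed. In case (2), we first arrange that $Q_O'\circ\varphi\ne0$ at that point, and then all small changes are available. So none of these polynomials is identically zero.

Let $\mathcal T_f$ be the complement of all these small sets. ∎

### 5.3. Proof of Corollary 2.2

Choose an orbit $O$ of least period among the periodic orbits of both maps. By symmetry, suppose it belongs to $f$. Since $\deg Q_O\le2k$, equation (2.1) shows that $-Q_O\circ\varphi$ and $-Q_O\circ\tilde\varphi$ have the same spectrum.

In particular, $Q_O\circ\tilde\varphi$ has integral zero for some invariant measure. So $\tilde\varphi$ takes values in $\varphi(O)$ along some full orbit $\tilde O$. By Theorem 2(3), this orbit is periodic and $\#\tilde O\le\#O$. Minimality of the period gives $\tilde\varphi(\tilde O)=\varphi(O)$. Thus $Q_O=Q_{\tilde O}$. Both systems are regular by Theorem 2(2), and Theorem 1 applies. ∎

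### 5.4. Proof of Proposition 2.3

The transfer function in (R1) is constant on $O$, so $E(v)=\sum_v\psi^*$. We claim that
$$E_0:=\inf_vE(v)>0 .$$
By expansivity, each homoclinic orbit has a point at a definite distance from $O$. If the energies tended to zero, a limit of these points would contradict (R1).

Segments with ends close to $p$ can be concatenated. The product $v_1\cdots v_k$ is the segment of length $\sum\ell(v_j)$ whose orbit shadows $O$, then $v_1,\dots,v_k$, and then $O$. Put $\mathbf0=(p,N)$, with energy zero. This agrees with the notation of Section 2.4.

Fix a small open ball $U$ about $p$ and then a large integer $m$. A time $k$ is a *cut* for the orbit of $x$ if
$$f^{k+jN}x\in U\quad\text{for all }|j|\le m .$$
At a cut, the orbit is within $C\kappa^m$ of $p$, where $\kappa<1$ is the hyperbolicity rate. The piece between two consecutive cuts, preceded and followed by $O$, is therefore $C\kappa^m$-shadowed by a unique segment.

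This segment is $\mathbf0$ if the cuts differ by $N$. Otherwise the orbit is outside $U$ at time $(m+1)N$ after the first cut, and the segment represents a homoclinic orbit. Let $\mathcal A$ be the set of segments of this second kind, which we call *letters*. Every homoclinic orbit is a word in $\mathcal A\cup\{\mathbf0\}$.

By expansivity, there are at most $e^{C\ell}$ letters of length $\ell$. By (R1) and compactness, the sum of $\psi^*$ over any sufficiently long stretch without cuts is bounded below by a positive constant. Together with $E_0>0$, this gives $c>0$ such that
$$E(v)\ge c\,\ell(v)\qquad(v\in\mathcal A).\tag{5.8}$$

Let $\Omega$ be the set of sequences in $\mathcal A\cup\{\mathbf0\}$ that are eventually $\mathbf0$. Two sequences that first differ at place $k$ are at distance $\kappa^{k/2}$. Each $\omega\in\Omega$ has an energy. Put $\Delta(v\omega)=E(v\omega)-E(\omega)$. Then
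$$\Delta(\mathbf0\omega)=0,\qquad|\Delta(v\omega)-E(v)|\le C\kappa^m\le E_0/2,\qquad\operatorname{Lip}\Delta(v\,\cdot)\le C.\tag{5.9}$$

The second estimate follows by summing the exponentially decaying shadowing errors. For the third, write $\Delta(v\omega)=\sum_n(\psi(x_n)-\psi(x_n'))$, where the orbits of $v\omega$ and $\omega$ are aligned so that $\omega$ starts at time $0$. The terms with $n\ge k/2$ total $O(\kappa^{k/2})$. Changing $\omega$ after place $k$ moves each earlier $x_n$ and $x_n'$ by $O(\kappa^{k-n})$.

By (5.9), the energy of a word is at least half the total energy of its letters. So words of bounded energy contain boundedly many letters, drawn from a finite set. Consequently:

> **(∗)** Any sequence of distinct homoclinic orbits of bounded energy has a subsequence of the form $v_1\mathbf0^{n_1}v_2\cdots\mathbf0^{n_{k-1}}v_k$, where $k\ge2$, the $v_j$ are fixed segments representing homoclinic orbits, and all $n_j\to\infty$.

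Along this subsequence the energies tend to $\sum E(v_j)$, and the orbits accumulate only on $O$ and the orbits $v_j$.

It follows that $\Gamma$, $\Gamma+\Gamma$ and $\Gamma+\Gamma+\Gamma$ are closed, and that every accumulation point of $\Gamma$ lies in $\Gamma+\Gamma$. By (R3), each $E(v)$ is isolated. Also by (R3), distinct elements of $\Gamma$ can tend to $E(v)+E(w)$ only through single orbits that break into the two pieces $v$ and $w$. ∎

### 5.5. Proof of Theorem 3

**Step 1: unique coding at low energy.** By (∗), the union of the homoclinic orbits of energy at most $2L+2$ has countable closure $\mathcal K$. Choose $U$ with $\partial U\cap\mathcal K=\emptyset$. Then choose $m$ so large that the shadowing errors are smaller than $d(\mathcal K,\partial U)$. Let
$$\mathcal A_0=\{v\in\mathcal A\mid E(v)\le2L+2\},$$
which is a finite set.

A letter in $\mathcal A_0$ visits $U$ at exactly the same times as the piece from which it came. These times are also unchanged by concatenation. Hence the cuts of a word in $\mathcal A_0\cup\{\mathbf0\}$ are exactly its junctions, and distinct words give distinct segments. Every homoclinic orbit of energy at most $L$ is represented by exactly one such word that begins and ends with a letter.

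For $\mathcal A'\in\{\mathcal A_0,\mathcal A\}$, let $t_{\mathcal A'}(q)$ be the abscissa of convergence of $\sum e^{-qE-t\ell}$, summed over the words in $\mathcal A'\cup\{\mathbf0\}$. By expansivity and specification, $P(-q\psi)$ is the exponential growth rate of $\sum e^{-qE(v)}$ over segments of length $\ell$ with ends in any fixed small neighbourhood of $p$. If this neighbourhood is small enough, all those segments are words in $\mathcal A\cup\{\mathbf0\}$. Thus
$$t_{\mathcal A_0}(q)\le P(-q\psi)\le t_{\mathcal A}(q).\tag{5.10}$$

**Step 2: an equation for the abscissa.** Put $\zeta=e^{-Nt}$. On bounded Lipschitz functions on $\Omega$, define
$$\mathcal Cg(\omega)=g(\mathbf0\omega),\qquad\mathcal Mg(\omega)=\sum_{v\in\mathcal A'}e^{-q\Delta(v\omega)-t\ell(v)}g(v\omega),$$
$$\mathcal Rg(\omega)=\sum_{n\ge0}\zeta^n\big(g(\mathbf0^n\omega)-g(\mathbf0^\infty)\big).$$
For $t$ in a small fixed complex disc, $\mathcal R$ is uniformly bounded. On this disc, (5.8) and (5.9) give $\|\mathcal M\|\le e^{-qE_0/3}$ for large $q$. The operators $\mathcal M$ for the two alphabets differ by $O(e^{-Lq})$.

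Let $g=(1-\mathcal{RM})^{-1}1$, and put
$$\Sigma(q,t)=\mathcal Mg(\mathbf0^\infty)=\sum_{k\ge1}\mathcal M(\mathcal{RM})^{k-1}1(\mathbf0^\infty).\tag{5.11}$$
From $g=1+\mathcal{RM}g$ we obtain
$$(1-\zeta\mathcal C)g=1-\zeta+\mathcal Mg-\Sigma .$$
So $(\zeta\mathcal C+\mathcal M)g=g$ whenever
$$t=\Xi(q,t):=\frac t{1-e^{-Nt}}\,\Sigma(q,t).\tag{5.12}$$

The function $\Xi$ is holomorphic in $t$ and is $O(e^{-qE_0/3})$. So (5.12) has a unique small solution, which is real. At this solution $g$ is uniformly close to $1$. Hence $(\zeta\mathcal C+\mathcal M)^j1(\mathbf0^\infty)$ is bounded away from $0$ and $\infty$. This quantity is the sum of $e^{-qE-t\ell}$ over words with $j$ symbols, so the solution is $t_{\mathcal A'}(q)$.

The solutions for the two alphabets differ by $O(e^{-Lq})$. By (5.10), we may use $\mathcal A_0$ from now on. Write $\Xi=\sum_j\Xi_j(q)t^j$. Lagrange inversion gives
$$P(-q\psi)=\Xi_0+\Xi_0\Xi_1+\Pi+O(e^{-Lq}),\tag{5.13}$$
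where $\Pi$ is a polynomial in finitely many $\Xi_j$, all of whose monomials have degree at least three. At the same accuracy, we may truncate (5.11) at $k=\lceil3L/E_0\rceil$.

**Step 3: the distribution.** Truncate also the sum defining $\mathcal R$ at $n=n_1$. The $k$th term of (5.11) then becomes a finite sum. It runs over words $v_1\mathbf0^{j_1}v_2\cdots v_k$ with gaps $j_i\le n_1$, together with a choice of gaps at which the word is broken. Each summand is
$$(-1)^{\#\text{breaks}}\;e^{-t\,(\text{total length})}\;e^{-q\,(\text{sum of the energies of the pieces})}.\tag{5.14}$$

Its Taylor coefficients in $t$ are thus Laplace transforms of signed measures on a fixed compact subset of $\Gamma$. As $n_1\to\infty$, these transforms converge for every complex $q$. For imaginary $q$ they obey a uniform polynomial bound, because $\|\mathcal M\|\le C(1+|q|)$ there. So the measures converge as distributions.

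Therefore each $\Xi_j$ is the Laplace transform of a distribution $\rho_j$ with compact support in $\Gamma$. Replacing products by convolutions in (5.13) defines $\rho$.

For uniqueness, suppose a compactly supported distribution has Laplace transform $O(e^{-Lq})$. Convolve it with a smooth function supported in $[0,\varepsilon]$, and multiply the transform by $e^{Lq}$. The result is entire of exponential type, and bounded on the imaginary axis and the positive real axis. By the Phragmén–Lindelöf principle, it is bounded on the right half-plane. By the Paley–Wiener theorem, the convolution vanishes on $(-\infty,L)$. Hence so does the distribution.

**Step 4: local form.** Let $0<2E(v)<L$, and first suppose that $v$ is the word from Step 1. The point $E(v)$ is isolated in $\Gamma$ and is not in $\Gamma+\Gamma$. So near it, (5.12) and (5.14) give
$$\rho=\rho_0=\frac1N\delta_{E(v)},\qquad\rho_1=\Big(\frac12-\frac{\ell(v)}N\Big)\delta_{E(v)} .$$

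Near $2E(v)$, condition (R3) shows that $\Pi$ contributes nothing, and that $\rho_0*\rho_1$ is the convolution of these two atoms. By Proposition 2.3 and (5.14), near $2E(v)$ we have
$$N\rho_0=\lim_{n_1\to\infty}\sum_{n=0}^{n_1}\big(\delta_{E(v\mathbf0^nv)}-\delta_{2E(v)}\big).$$
Adding the two contributions gives (2.4).

Finally, for short $I$, lengthening $v$ by $N$ increases both the limit in (2.4) and $\ell(v)/N$ by one. So the formula holds for every representing segment. ∎

### 5.6. Proof of Theorem 4

Use adapted metrics, so that for both maps
$$\|Df^{-1}|E^u\|\le\kappa<1,\qquad\|Df\|\le\Lambda .$$
Distances and derivatives below are taken along unstable leaves. We use leafwise exponential charts, and write $W^u_\delta(x)$ for the closed leafwise ball.

Fix compact sets $J_0^u\subset J^u$ and $J_0^s\subset J^s$ with non-empty interior. Choose a small $\delta$ such that $W^u_{3\delta}(x)\subset J^u$ for all $x\in J_0^u$. Fix such an $x$, and put
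$$F=H^u,\qquad B_j=W^u_\delta(f^jx)\quad(j\in\mathbb Z).$$
We will bound every derivative of $F$ on $B_j$, uniformly in $x$ and $j$. This is clear for $j\le0$.

**Step 1: points with controlled derivatives.** There is $m_0$ such that $f^{-m_0}J^s$ meets every unstable ball of radius $\delta$. Hence $f^{-m_0-m}J^s$ meets every unstable ball of radius $\delta\kappa^m$. Inside $W^u_{3\delta}(f^nx)$, with $n\ge0$, these intersection points lie in $Z$.

Apply hypothesis (2) and the identity $F=\tilde f^{-m_0-m}Ff^{m_0+m}$. With $a=\log\Lambda/|\log\kappa|$, we obtain:

- **(a)** $B_n$ contains a point $z_0$ at which the $k$-jet of $F$ is bounded by a constant $C_k$, for every $k$.
- **(b)** Every ball of radius $r$ in $W^u_{3\delta}(f^nx)$ contains a point where $\|DF\|\le Cr^{-a}$.

Now let $A$ be large, and assume inductively that
$$\|DF\|\le A\quad\text{on }B_j\text{ for all }j\le n.\tag{5.15}$$
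We show that $\|DF\|\le\Lambda A^{1/2}$ on $B_n$. All constants below are independent of $A$, $n$ and $x$.

**Step 2: higher derivatives.** We claim that
$$\|D^kF\|\le C_kA^k\quad\text{on }B_j,\qquad j\le n.\tag{5.16}$$
Multiply the metric on the source by $A$, so that $F$ becomes $1$-Lipschitz on these balls. Let $R_j=1+\sup_{B_j}\|\nabla^kF\|$ in the new metric. By interpolation, the $i$th derivative is at most $C_kR_j^{(i-1)/(k-1)}$ for $1\le i\le k$.

Since $f^{-1}B_{j+1}\subset B_j$, the chain rule for $F=\tilde fFf^{-1}$ gives
$$R_{j+1}\le\Lambda\kappa^kR_j+C_kR_j^{(k-2)/(k-1)} .$$
For $k$ large enough that $\Lambda\kappa^k\le\frac12$, this bounds $R_j$ uniformly. The smaller values of $k$ follow by interpolation.

**Step 3: polynomial approximation.** Put
$$\tau=\Big\lceil\frac{\log A}{2\log\Lambda}\Big\rceil,\qquad T=\Big\lceil\frac{2\log A}{|\log\kappa|}\Big\rceil,\qquad\gamma=\frac1{8a}\le\frac18 .$$
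Then $\tau<T$, $\kappa^\tau\le A^{-4\gamma}$ and $\kappa^T\le A^{-2}$. On the ball $B=W^u_{2\delta}(z_0)\supset B_n$, consider
$$G=\tilde f^{-\tau}\circ F=\tilde f^{T-\tau}\circ F\circ f^{-T},\qquad V=\{z\in B\mid d(Gz,Gz_0)\le A^{-2\gamma}\}.$$
All charts are centred at $z_0$ and its successive images. Note that $f^{-T}B\subset B_{n-T}$.

We claim that there are a constant $b$ and a smooth map $\hat G$ on $B$ such that
$$\|\hat G\|_{C^k}\le C_kA^b\ \text{ for every }k,\qquad\|DG-D\hat G\|\le A^{-1}\ \text{ on }V.\tag{5.17}$$
The essential point is that $b$ does not depend on $k$.

Write $\tilde f^{T-\tau}\circ F=g_\nu\circ\cdots\circ g_1\circ g_0$. Here $g_0=F$, and each other factor is an iterate of $\tilde f$ of length at most $\gamma\log A/\log\Lambda$. We can take $\nu$ bounded independently of $A$. For $i\ge1$ we have $\|D^kg_i\|\le C_kA^{\gamma k}$.

For $z\in V$, the argument of $g_0$ has size $O(A^{-2})$. The arguments of the other factors have size at most $A^{-2\gamma}$, because $\tilde f^{-1}$ contracts unstable leaves.

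Replace each $g_i$ by its Taylor polynomial of degree $K$. On balls of twice these radii, the $C^1$ error is at most $C_KA^{1-\gamma K}$; for $g_0$ this uses (5.16). The first two derivatives of each factor are $O(A^2)$. So composition magnifies the errors by a power of $A$ whose exponent does not depend on $K$.

Fix $K$ large enough that the approximating points stay in the doubled balls and the total $C^1$ error is at most $A^{-1}$. The composition of the Taylor polynomials is a polynomial $\mathcal P$ of bounded degree, with coefficients $O(A^b)$ for some $b$. All derivatives of $f^{-T}$ are bounded, so $\hat G=\mathcal P\circ f^{-T}$ satisfies (5.17).

**Step 4: the set $V$ contains a ball of radius $\eta=A^{-\gamma/a}$.** By (a), the derivatives of $G$ at $z_0$ of each order are $O(A^{-4\gamma})$. Let $G_K$ be the Taylor polynomial of $G$ at $z_0$, of a new degree $K$.

The maps $F\circ f^{-T}$ and $\tilde f^{-(T-\tau)}\circ G_K$ have the same $K$-jet at $z_0$. Both have bounded derivatives of every order. For the first, this follows from (5.16), since each derivative of $f^{-T}$ is $O(A^{-2})$. So they differ by $O(\eta^{K+1})$ on $W^u_\eta(z_0)$.

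Applying $\tilde f^{T-\tau}$, we find that $G$ and $G_K$ differ there by $O(\Lambda^T\eta^{K+1})$. Since $\Lambda^T\le\Lambda A^{2a}$, this is at most $A^{-1}$ when $K$ is large. Hence $W^u_\eta(z_0)\subset V$.

**Step 5: the set $V$ is all of $B$.** Let $B'$ be the largest closed ball centred at $z_0$ and contained in $V$. Its radius is at least $\eta$.

We apply the sampling inequality (6.1) to $D\hat G$ on $B'$. By (b), every ball of radius $c_k\eta$ in $B'$ contains a point where
$$\|DG\|\le C_k\kappa^\tau\eta^{-a}\le C_kA^{-3\gamma}.$$
Using (5.17), and taking $k$ large, we obtain
$$\sup_{B'}\|DG\|\le C_k\big(A^{-3\gamma}+\eta^kA^b\big)\le CA^{-3\gamma}.$$
For large $A$, the inequality defining $V$ is therefore strict on $B'$. By maximality, $B'=B$.

Since $F=\tilde f^\tau\circ G$, it follows that $\|DF\|\le\Lambda^\tau\le\Lambda A^{1/2}$ on $B_n$. Hence $\|DF\|\le\Lambda^2A^{1/2}\le A$ on $B_{n+1}$. This closes the induction for one fixed large $A$. Thus (5.15) and (5.16) hold for all $n$. The same argument for $f^{-1}$ bounds the derivatives of $H^s$.

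**Step 6: extension.** Define $Z_0\subset Z$ using $J_0^u$ and $J_0^s$. By mixing, $Z_0\cap f^{-1}Z_0$ is dense.

If $x,x'\in Z_0$ are close, then the point $[x,x']\in W^u_\delta(x)\cap W^s_\delta(x')$ belongs to $Z$. So $H^u$ and $H^s$ agree at this point. The derivative bounds now give
$$d(H^ux,H^ux')\le C\,d(x,x')$$
in the ambient metrics. Therefore $H^u|_{Z_0}$ extends to a continuous map $h$, and $h\circ f=\tilde f\circ h$.

Let $x\in Z_0$ and $z\in W^u_{\delta/2}(x)$. Choose $x_j\in Z_0$ tending to $z$. Then $[x,x_j]\to z$ in the leaf, and $d(H^u[x,x_j],hx_j)\to0$. Thus $h(z)=H^u(z)$.

So $h$ satisfies uniform $C^k$ bounds on a dense family of unstable discs. By the Arzelà–Ascoli theorem, it does so on all unstable discs. The same holds for stable discs. By Journé's theorem, $h$ is $C^\infty$. Enlarging $J_0^u$ and $J_0^s$ does not change $h$, so $h=H^u$ on all of $Z$. ∎

## 6. Background material

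**Hyperbolicity.** We use expansivity, shadowing with exponentially decaying errors, local product structure and specification [KH95]. A transitive Anosov diffeomorphism of a connected manifold is mixing. For each $\delta>0$, every sufficiently large stable ball meets every unstable ball of radius $\delta$.

The leaves are uniformly $C^\infty$. In unstable charts along an orbit, the chain rule gives $\|D^kf^{-n}\|\le C_k\kappa^n$ and $\|D^kf^n\|\le C_k\Lambda^{kn}$ for $k\ge1$.

**Local normal form.** A non-resonant hyperbolic fixed point is $C^\infty$ linearisable [S58]. Let $L_0$ be the linear model of $f^N$. The equation $S_N\psi=\chi\circ L_0-\chi$ has a unique formal solution with $\chi(0)=0$, because $\lambda^k\ne1$ for $k\ne0$.

Realise this series by a smooth function, and cut off the flat remainder. Split the remainder as $r_1+r_2$, with $r_1$ flat along $\{y=0\}$ and $r_2$ flat along $\{s=0\}$. The correction
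$$\sum_{j\ge1}r_1\circ L_0^{-j}-\sum_{j\ge0}r_2\circ L_0^j$$
converges locally with all derivatives and completes the solution.

Let $\chi_K$ be a Taylor polynomial of $\chi$ of high degree, and put $r_K=S_N\psi-\chi_K\circ L_0+\chi_K$. At points of $\{y=0\}$, the $2$-jet of $\chi$ is that of $\chi_K-\sum_{j\ge0}r_K\circ L_0^j$, summed term by term. There is a similar formula on $\{s=0\}$. This gives the dependence on the potential used in Section 5.2.

**Three theorems.**

- *Mañé's lemma* [LT03]. A Hölder function with non-negative integral for every invariant measure differs from a non-negative function by a continuous coboundary.
- *The Livšic theorem* [LMM86]. A $C^\infty$ function with zero sum on every periodic orbit equals $g\circ f-g$ for some $C^\infty$ function $g$.
- *Journé's theorem* [J88]. A function that is uniformly $C^\infty$ along two transverse continuous foliations with uniformly smooth leaves is $C^\infty$.

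**Sampling.** For each $k$ there are $c_k,C_k>0$ with the following property. Let $B'$ be a Euclidean ball of radius at least $\eta$, and let $\mathcal N\subset B'$ meet every ball of radius $c_k\eta$ contained in $B'$. Then
$$\sup_{B'}|g|\le C_k\Big(\sup_{\mathcal N}|g|+\eta^k\|g\|_{C^k}\Big).\tag{6.1}$$
Indeed, each point of $B'$ lies in a ball of radius $\eta$ inside $B'$. On that ball, $g$ differs from a polynomial of degree less than $k$ by $O(\eta^k\|g\|_{C^k})$. By compactness, the supremum of such a polynomial is at most twice its supremum on a sufficiently fine net.
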